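\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Haar}{Haar}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\bG}{\bar{G}}
\newcommand{\bT}{\bar{T}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\inv}{\mathsf{a}}
\newcommand{\git}{/\!\!/}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
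\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Character varieties of closed surfaces admit no log-canonical coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Sigma$ be a closed oriented surface of genus $g\geq 3$ and let $\mathsf G$ be a connected nonabelian reductive complex group. We prove that no component of the $\mathsf G$-character variety of $\Sigma$ has rational coordinates that are log-canonical for the Goldman bracket. Consequently, no birational model of it carries a compatible cluster or generalized cluster structure, and the skein algebra of $\Sigma$ is not birational to a quantum torus. More strongly, the symplectic volume form is not birationally equivalent to the invariant form of a torus. We also show that for $g\geq 2$ and $n$ a prime power, the smooth twisted $\SL_n$-character variety is not stably rational. The obstruction is the ramification of the universal torsor, which we estimate one handle at a time in a chart built from the Poisson dual group.
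\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview}
Rational functions $x_1,\ldots,x_d$ on a $d$-dimensional Poisson variety $X$ form a \emph{log-canonical coordinate system} if they generate $\C(X)$ and satisfy $\{x_i,x_j\}=\omega_{ij}x_ix_j$ with $\omega_{ij}\in\C$. Every extended cluster of a compatible cluster structure, ordinary or generalized, is such a system. Since the work of M.~Gekhtman, M.~Shapiro and A.~Vainshtein~\cite{GSV03}, finding one has been the usual first step in constructing a cluster structure. M.~Gekhtman and D.~Voloshyn~\cite{GV} carried out this program for all Belavin--Drinfeld Poisson duals of $\SL_n$.

The standard Poisson dual belongs to a larger family, the moduli spaces of local systems on surfaces~\cite{Shen}. When the surface has punctures or marked boundary points, and flags are chosen at those points, these spaces have compatible cluster structures~\cite{GSV05,FG,GS}. All of these constructions start from an ideal triangulation, so none applies to a closed surface.

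\paragraph{Closed surfaces.} It is natural to ask whether the character variety of a closed surface has a cluster structure of some other origin. There is evidence on both sides. Coordinates of Fenchel--Nielsen type exist in every genus (see~\cite{BD}), but they involve eigenvalues of monodromies and therefore live on a finite cover. For $\SL_2$ in genus two, L.~Chekhov and M.~Shapiro~\cite{CS} found a cluster description of type $X_7$. On the other hand, physical arguments indicate that closed surfaces of higher genus have no BPS quiver~\cite{ACC}. We are not aware of an earlier proof of non-existence for any group or genus.

In this paper, we answer the question for all nonabelian reductive groups and all $g\geq 3$. The first step of the program already fails: there is no log-canonical coordinate system, even if its members are allowed to have arbitrary poles.

\paragraph{Connection to other problems.}
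\begin{enumerate}[1)]
\item Among the problems listed in~\cite{GV} is D.~Gaiotto's conjecture that Coulomb branches carry cluster structures. G.~Schrader and A.~Shapiro~\cite{SS} proved it for quiver gauge theories without loops. A closed surface defines a gauge theory with group $\mathrm{SU}(2)^{3g-3}$ and $2g-2$ half-hypermultiplets~\cite{Ga}. In physics, its Coulomb branch on a circle is identified with the $\SL_2$-character variety, up to a finite central quotient~\cite{GMN}. Granting this identification, Theorem~\ref{t:main} shows that the conjecture does not extend beyond matter of cotangent type.
\item For punctured surfaces, the quantum trace~\cite{BW} embeds the skein algebra in a quantum torus. Corollary~\ref{c:skein} rules out any birational version of such a map for closed surfaces of genus at least three.
\item Theorem~\ref{t:main} is not a consequence of irrationality, since the $\GL_2$-character variety is rational~\cite{RBC}. Nevertheless, the same circle of ideas shows that the twisted $\SL_n$-character varieties are not stably rational when $n$ is a prime power (Theorem~\ref{t:irr}).
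\end{enumerate}

\paragraph{The approach.} We refine the obstruction of Artin--Mumford~\cite{AM} and Colliot-Th\'el\`ene--Ojanguren~\cite{CTO} by taking the volume form into account. Along any hypersurface of an affine space, the form $\bigwedge d\log x_i$ has order $0$ or $-1$. We prove that the universal torsor of the character variety can ramify only along divisors on which the symplectic volume form \emph{vanishes}. In log-canonical coordinates, the torsor would thus be unramified in codimension one on an affine space, and all its cohomological invariants would be zero. We show that they are not.

Several ingredients are borrowed. Unramified Brauer groups were used against Darboux-type coordinates in~\cite{CKPR,Pr}, in connection with the Gelfand--Kirillov conjecture. The chart of Section~\ref{s:pants} is that of V.~Fock and A.~Goncharov~\cite{FG}; we derive it again in order to follow the volume form. The gluing of volume forms is due to E.~Witten~\cite{Wi}. The Weyl group action at a puncture was studied in~\cite{GS}. The use of traces with poles in Section~\ref{s:irr} goes back to M.~Culler and P.~Shalen~\cite{CuS}.

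\paragraph{Organization of the paper.} Section~\ref{s:setup} defines the varieties and the torsor, and Section~\ref{s:results} states the results. Section~\ref{s:back} collects the background. In Section~\ref{s:charts}, we construct toric charts for a pair of pants and for a handle, and we glue them. In Section~\ref{s:ram}, we estimate the ramification of the torsor, and in Section~\ref{s:nonvan}, we show that its invariants are nonzero. The main results are deduced in Section~\ref{s:proofs}.

\subsection{Character varieties and the universal torsor}\label{s:setup}
The ground field is $\C$, and $\Sigma$ is a closed oriented surface of genus $g\geq 2$.

\paragraph{The varieties.} Let $G$ be a simply connected simple group with center $Z$, and set $\bG:=G/Z$. For $\zeta\in Z$, define
\[
R_{G,\zeta}:=\Big\{(A_1,B_1,\ldots,A_g,B_g)\in G^{2g}\ \Big|\ \prod_{i=1}^g[A_i,B_i]=\zeta\Big\},\qquad X_{G,\zeta}:=R_{G,\zeta}\git G.
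\]
The variety $R_{G,\zeta}$ is irreducible of dimension $(2g-1)\dim G$; see~\cite{Li,LS}. The group $Z^{2g}$ acts on it by multiplying the entries. By a \emph{character variety of $\Sigma$} we mean a variety
\begin{equation}\label{eq:X}
X=\big(X_{G_1,\zeta_1}\times\cdots\times X_{G_k,\zeta_k}\times \mathbb S^{2g}\big)/\Gamma,
\end{equation}
where $k\geq 1$, $\mathbb S$ is a torus, and $\Gamma$ is a finite subgroup of $(Z_1\times\cdots\times Z_k\times\mathbb S)^{2g}$. For a connected nonabelian reductive group $\mathsf G$, every irreducible component of $\Hom(\pi_1\Sigma,\mathsf G)\git\mathsf G$ is of this form. A dense open subset of $X$ carries the Goldman symplectic form~\cite{Go}. We denote its top exterior power by $\Omega_X$.

\paragraph{The torsor.} Let $(G,\zeta):=(G_1,\zeta_1)$ and $R:=R_{G,\zeta}$. The group $\bG$ acts generically freely on $R/Z^{2g}$ (see Section~\ref{s:handle}). The generic fiber of the rational quotient map is therefore a $\bG$-torsor $E$ over the field
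\[
\bar K:=\C(R)^{\bG\times Z^{2g}}\subseteq\C(X).
\]
We call $E$, and its extension to any larger field, the \emph{universal torsor}. A torsor over a field is \emph{unramified} at a discrete valuation if it extends to a torsor over the completed valuation ring.

\subsection{Main results}\label{s:results}
\begin{theorem}\label{t:main}
Let $X$ be a character variety of a closed surface of genus $g\geq 3$, and let $d:=\dim X$. There are no generators $x_1,\ldots,x_d$ of the field $\C(X)$ such that $\Omega_X$ is a constant multiple of $d\log x_1\wedge\cdots\wedge d\log x_d$. In particular:
\begin{enumerate}[1)]
\item The Goldman bracket admits no log-canonical coordinate system;
\item No birational model of $X$ carries a compatible cluster structure, generalized cluster structure, or cluster Poisson structure.
\end{enumerate}
\end{theorem}

The theorem rests on the following two statements, which are proved in Sections~\ref{s:ram} and~\ref{s:nonvan}.

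\begin{proposition}\label{p:est}
Let $g\geq 3$, and let $D$ be a prime divisor on a normal birational model of $X$. If the universal torsor is ramified at $D$, then $1+\ord_D\Omega_X\geq g/2$.
\end{proposition}

\begin{proposition}\label{p:nonvan}
For $g\geq 2$, some normalized cohomological invariant of $\bG$ is nonzero on the universal torsor over $\C(X_{G,\zeta})$. If $G=\SL_n$, then the Brauer class of this torsor has order $n$.
\end{proposition}

If $\zeta$ is a primitive $n$th root of unity, then $X_{\SL_n,\zeta}$ is smooth and affine. By nonabelian Hodge theory, it is diffeomorphic to a moduli space of Higgs bundles. The latter is birational to the cotangent bundle of a moduli space of vector bundles, and so it is rational by~\cite{KS}.

\begin{theorem}\label{t:irr}
Let $g\geq 2$, let $n>1$ be a prime power, and let $\zeta$ be a primitive $n$th root of unity. Then $X_{\SL_n,\zeta}$ is not stably rational.
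\end{theorem}

A \emph{quantum torus} is a $\C(q)$-algebra with generators $x_i^{\pm1}$ and relations $x_ix_j=q^{c_{ij}}x_jx_i$, where $c_{ij}\in\Z$.

\begin{corollary}\label{c:skein}
For $g\geq 3$, the skew field of fractions of the Kauffman bracket skein algebra of $\Sigma$ is not $\C(q)$-isomorphic to that of a quantum torus.
\end{corollary}

Theorem~\ref{t:main} makes no claim in genus two, in agreement with~\cite{CS}. Apart from the cases covered by Theorem~\ref{t:irr}, we do not decide genus two for groups of higher rank.

\section{Background}\label{s:back}
In this section, we fix the notation and state the known results that we use.

\subsection{Volume forms and valuations}
The symbol $\doteq$ denotes equality up to a nonzero constant factor. Wedge products of forms are often written as ordinary products. Dividing a top form by the pullback of a top form on a base gives a relative form along the fibers. Dividing an invariant top form by the Haar form of a group that acts generically freely gives a form on the quotient. The invariant top form on a torus $\T$ is denoted by $\Omega_\T$.

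By a \emph{valuation} of a function field $K$ we mean either the trivial valuation or $v=c\ord_D$, where $c\in\mathbb Q_{>0}$ and $D$ is a prime divisor on a normal model of $K$. This class is closed under restriction to subfields and under extension to finite field extensions. The \emph{log discrepancy} of $v$ with respect to a nonzero rational top form $\Omega$ is
\[
\ld_\Omega(v):=c\,(1+\ord_D\Omega),
\]
and it is zero for the trivial valuation. Given coordinates $x_1,\ldots,x_d$ on a torus and $\lambda\in\mathbb R^d$, put $v_\lambda(\sum c_mx^m):=\min\{\langle\lambda,m\rangle\mid c_m\neq0\}$. For $\lambda\in\mathbb Q^d$, we call $v_\lambda$ a \emph{monomial valuation}.

For a nontrivial $v$, let $\eta_v$ be the product of the logarithmic differentials of a uniformizer and of units whose residues form a transcendence basis of the residue field. Then
\begin{equation}\label{eq:eta}
\ld_{f\eta_v}(v)=v(f),\qquad f\in K^*.
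\end{equation}

\begin{lemma}\label{l:ld}
The following statements hold:
\begin{enumerate}[1)]
\item The log discrepancy does not change when $v$ and $\Omega$ are extended to a finite extension of $K$;
\item If $\Omega\doteq\Omega_1\cdots\Omega_s\,d\log f_1\cdots d\log f_m$, where $\Omega_i$ is a top form of a subfield $K_i\subseteq K$, then $\ld_\Omega(v)\geq\sum_i\ld_{\Omega_i}(v|_{K_i})$;
\item On a torus, $\ld_{\Omega_\T}(v)\geq0$, and equality holds if and only if $v$ is monomial.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1) is the Riemann--Hurwitz formula. A product of logarithmic differentials has at most a simple pole along any divisor, so its log discrepancy is nonnegative. Part 2) follows from this and from~\eqref{eq:eta} applied to each $\Omega_i$; if $v|_{K_i}$ is trivial, write $\Omega_i$ in terms of any transcendence basis. For Part 3), let $v$ be nontrivial and change the coordinates monomially so that $v(x_2)=\cdots=v(x_d)=0$. Then $\Omega_\T$ has a pole along $v$ if and only if $v(x_1)\neq0$ and the residues of $x_2,\ldots,x_d$ are algebraically independent. This says that $v$ is monomial.
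\end{proof}

\subsection{Cohomological invariants}\label{s:inv}
A \emph{normalized cohomological invariant} $\inv$ of an algebraic group assigns to each torsor over each field $F\supseteq\C$ a class in $H^m(F,\Z/N)$, where $m\geq1$. It is functorial in $F$ and vanishes on trivial torsors. We identify $H^2(F,\Z/N)$ with the $N$-torsion of $\Br F$. We use the following facts.
\begin{enumerate}[(I1)]
\item If a torsor is unramified at $v$, then its invariants have zero residue at $v$ \cite[Part~I, Theorem~11.7]{GMS}.
\item A class in $H^m(\C(x_1,\ldots,x_d),\Z/N)$ with zero residues along all irreducible hypersurfaces of $\mathbb A^d$ is zero \cite[Part~I, Theorem~10.1]{GMS}.
\item If an irreducible $F$-variety $V$ has a smooth $F$-point, then the map $H^m(F,\Z/N)\to H^m(F(V),\Z/N)$ is injective. Indeed, $F(V)$ embeds in a field of iterated Laurent series over $F$.
\item A $\bG$-torsor over $F$ has a \emph{Tits class} in $H^2(F,Z)$, and each character $\chi$ of $Z$ turns it into a Brauer class $\inv_\chi$. The map $\chi\mapsto\inv_\chi$ is an injective homomorphism into the group of invariants \cite[Theorem~2.4]{BM}. If $Z=1$, then the Rost invariant of $G$ is a nonzero normalized invariant \cite[Part~II]{GMS}.
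\end{enumerate}

\begin{lemma}\label{l:spec}
Let a group $H$ act generically freely on an irreducible variety $M$, and let $\inv$ be an invariant of $H$ that vanishes on the generic torsor of this action. If $E'$ is an $H$-torsor over $F$ such that the twisted form ${}^{E'}\!M$ has a smooth $F$-point, then $\inv(E')=0$.
\end{lemma}
\begin{proof}
Over the function field of ${}^{E'}\!M$, the torsor $E'$ is isomorphic to the pullback of the generic torsor. Apply (I3).
\end{proof}

\subsection{Lie theory}
Fix opposite Borel subgroups $\B_\pm=T\N_\pm$ of $G$, and set $\bT:=T/Z$. Let $W$ be the Weyl group, $\alpha_i$ the simple roots, and $\rho$ the half-sum of the positive roots. Let $Q\subseteq P$ be the root and weight lattices, and let $Q^\vee\subseteq P^\vee$ be the cocharacter lattices of $T$ and $\bT$. We fix a representative $\bar w_0$ of the longest element $w_0$.

\paragraph{Types.} If $C$ lies in a Borel subgroup $\B$, its \emph{type} is its image in $\B/[\B,\B]\cong T$, where $\B$ is identified with $\B_+$ by conjugation. Let $\ch:G\to T/W$ be the adjoint quotient. It is smooth at regular elements and has a section. Over the regular elements, the variety of pairs $(C,\B)$ is the fiber product $G^{\mathrm{reg}}\times_{T/W}T$, so $W$ acts on it through the type. Regular elements are dense in each coset $t\N_\pm$. For these facts, see~\cite{St,Sl}.

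\paragraph{Haar forms.} Set $\Delta(t):=t^{-\rho}\prod_{\alpha>0}(t^\alpha-1)$. The symbols $dC$, $dt$, $du$, and so on denote the Haar forms of the corresponding groups, and $d\gamma$, $d\bar t$ denote those of $\bG$, $\bT$. The standard Jacobian formulas read
\begin{align}
dC&\doteq\Delta(t)^2\,dt\,d(\gamma T), && C=\gamma t\gamma^{-1};\label{eq:weyl}\\
dC&\doteq\Delta(t)\,t^{\pm\rho}\,dn\,du\,dt, && C=n\,tu\,n^{-1},\ n\in\N_\mp,\ u\in\N_\pm;\label{eq:spr}\\
dU&\doteq\delta^{-2\rho}\,du_+\,d\delta\,du_-, && U=u_+\delta u_-\in\N_+T\N_-.\label{eq:gauss}
\end{align}

\paragraph{Lusztig coordinates.} An element $n\in\N_-\cap\B_+w_0\B_+$ has a unique expression
\begin{equation}\label{eq:h}
n=n_+\,h(n)\,\bar w_0\,n_+',\qquad n_+,n_+'\in\N_+,\ h(n)\in T.
\end{equation}
Fix a reduced word $(i_1,\ldots,i_l)$ for $w_0$, and let $y_i(a)$ be the negative simple root subgroups. The products $y_{i_1}(a_1)\cdots y_{i_l}(a_l)$ with $a_k\neq0$ form an open torus $\T_0\subset\N_-\cap\B_+w_0\B_+$. For the standard choice of $\bar w_0$,
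\begin{equation}\label{eq:lus}
h(n)=\prod_{k}\beta_k^\vee(a_k)^{-1},\qquad h(n)^\rho\,dn\doteq\Omega_{\T_0},
\end{equation}
where $\beta_k^\vee:=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}^\vee$ runs over the positive coroots; see~\cite{Lu,Ri,GLO}. In particular, $h:\T_0\to T$ is a surjective homomorphism with connected kernel.

\paragraph{The symplectic volume.} The map $G^{2g}\to G$ given by the product of commutators is smooth at every tuple whose centralizer is finite~\cite{Go}. Witten's formula states that
\begin{equation}\label{eq:witten}
\Omega_{X_{G,\zeta}}\doteq\frac{\prod_i dA_i\,dB_i}{dC\,d\gamma},
\end{equation}
where division by $dC$ refers to this map. It is proved in~\cite{Wi,AMW} for the compact form of $G$. It extends to $G$ because both sides are algebraic and the compact locus is Zariski dense.

\section{Toric charts}\label{s:charts}
In this section, we put the volume form into toric shape on a finite cover of $X$, in a way that separates the handles of $\Sigma$.

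Let $\mathsf S$ be a compact surface with nonempty boundary and negative Euler characteristic. Its fundamental group is free, so $\Hom(\pi_1\mathsf S,G)$ has a Haar form $\Haar_{\mathsf S}$, which is well defined up to a sign. Pass to the cover on which a Borel subgroup containing the monodromy is chosen for each boundary circle $c$, and let $t_c$ be the corresponding type. Define the relative form
\begin{equation}\label{eq:omega}
\omega_{\mathsf S}:=\frac{\Haar_{\mathsf S}}{d\gamma\,\prod_c\Delta(t_c)\,dt_c}.
\end{equation}
The Weyl group of each boundary circle preserves it, since $\Delta(t)$ and $dt$ change by the same sign.

\subsection{The pair of pants and the Poisson dual}\label{s:pants}
Let $\mathsf P$ be a pair of pants. Let $\mathcal P$ be the variety of triples $(C_1,C_2,C_3)$ with $C_1C_2C_3=1$, together with Borel subgroups $\B_j\ni C_j$. Denote the types by $t_1,t_2,t_3$.

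\begin{lemma}\label{l:pants}
There exist an open subset $\mathcal P^\circ\subset\mathcal P$ on which $\bG$ acts freely, a torus $\T$, and an isomorphism $\mathcal P^\circ/\bG\cong T^3\times\T$ with the following properties:
\begin{enumerate}[1)]
\item The projection onto $T^3$ is $(t_1,t_2,t_3)$, and $\omega_{\mathsf P}\doteq\Omega_\T$;
\item For $z\in Z$, the map $(C_1,C_2)\mapsto(zC_1,z^{-1}C_2)$ preserves $\mathcal P^\circ$ and the projection onto $\T$;
\item For any fixed $t_1$ and $t_2$, the set $\mathcal P^\circ$ is dense among the points that have these types and for which $\B_1$ is opposite to $\B_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\B_1$ and $\B_2$ are opposite, and conjugate them to $\B_+$ and $\B_-$. The remaining freedom is conjugation by $\bT$. Write $C_1=t_1u_+$ and $C_2=t'u_-$, where $t'=w_0(t_2)$. Then
\[
U:=C_1C_2=(t_1u_+t_1^{-1})\,\delta\,u_-,\qquad\delta:=t_1t',
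\]
and the pair $(U,t_1)\in\B_+\B_-\times T$ determines $(C_1,C_2)$. By~\eqref{eq:spr} and~\eqref{eq:gauss},
\begin{equation}\label{eq:dual}
\frac{dC_1\,dC_2}{\Delta(t_1)\Delta(t_2)\,d\gamma}\doteq\frac{t_1^{\rho}\,(t')^{-\rho}\,du_+\,du_-\,dt_1\,dt'}{d\bar t}\doteq\frac{\delta^\rho\,dU\,dt_1}{d\bar t}.
\end{equation}

Next, suppose that $\B_3=n\B_+n^{-1}$ with $n\in\T_0$. Then $U=n\,tu\,n^{-1}$, where $t:=t_3^{-1}$ and $u\in\N_+$. In the notation of~\eqref{eq:h}, set
\[
n':=\bar w_0\,(t^{-1}n_+'t)\,u\,\bar w_0^{-1}\in\N_-.
\]
For fixed $n$ and $t$, the map $u\mapsto n'$ is an isomorphism, and $du\doteq dn'$. We have $n\,tu=n_+h(n)\,w_0(t)\,n'\bar w_0$. Hence $U\in\B_+\B_-$ if and only if $n'\in\B_+w_0\B_+$, and in this case
\begin{equation}\label{eq:delta}
\delta=h(n)\,h(n')\,w_0(t)\,\bar w_0^{\,2}.
\end{equation}

Define $\mathcal P^\circ$ by the above conditions together with $n'\in\T_0$. The slice $\B_1=\B_+$, $\B_2=\B_-$ of $\mathcal P^\circ$ is the torus $T^2\times\T_0^2$ with coordinates $(t_1,t_3,n,n')$. The group $\bT$ multiplies each Lusztig coordinate by a simple root or by its inverse, so it acts freely by translations. Since $w_0(t)^\rho=t^{-\rho}$, formulas~\eqref{eq:spr}, \eqref{eq:dual} and~\eqref{eq:delta} give
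\[
\omega_{\mathsf P}\,dt_1\,dt_2\,dt_3\doteq\frac{h(n)^\rho dn\cdot h(n')^\rho dn'\cdot dt_1\,dt_3}{d\bar t}.
\]
By~\eqref{eq:lus}, this is the invariant form of the quotient torus. The homomorphism $(n,n')\mapsto h(n)h(n')$ is $\bT$-invariant and surjective, and its kernel is connected. Therefore $\T_0^2/\bT\cong T\times\T$ for some torus $\T$. By~\eqref{eq:delta}, we may replace the coordinate $h(n)h(n')$ with $t_2$. This proves Part 1). The map in Part 2) does not change $U$, $n$ or $n'$, so Part 2) holds as well.

For Part 3), fix $\delta$ and consider the variety of pairs $(U,\B_3)$ with $U\in\B_3\cap\N_+\delta\N_-$. This intersection is transversal. Indeed, the orthogonal complement to the sum of the two tangent spaces at $U$ is
\[
\mathfrak n_3\cap\mathfrak b_+\cap\Ad_U\mathfrak b_-,
\]
where $\mathfrak n_3$ is the nilradical of the Lie algebra of $\B_3$, and this is zero because $\mathfrak b_+\cap\Ad_U\mathfrak b_-$ is a Cartan subalgebra. Thus the projection $(U,\B_3)\mapsto\B_3$ is smooth, and the points with $n\in\T_0$ are dense. For such $n$, formula~\eqref{eq:delta} identifies the fiber with the set of all $n'\in\N_-\cap\B_+w_0\B_+$, in which $\T_0$ is dense.
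\end{proof}

\begin{remark}
The element $U$ ranges over the big cell $\B_+\B_-$, which is the model $G^\dagger$ of the standard Poisson dual used in~\cite{GV}. For $\SL_n$, the function $\delta^{-\rho}$ in~\eqref{eq:dual} is the product of the frozen variables $h_{ii}(U)$ of~\cite{GV} for the trivial Belavin--Drinfeld triple.
\end{remark}

\subsection{The handle}\label{s:handle}
Let $\Y$ be the variety of pairs $(C_1,C_2)$ such that $C_1$ and $C_1C_2$ are regular semisimple and $C_2$ is conjugate to $C_1^{-1}$. The group $Z$ acts on $\Y$ as in Part 2) of Lemma~\ref{l:pants}. Let $\tilde\Y\subset\mathcal P$ consist of the points over $\Y$ with $t_1t_2=1$. It is a Galois cover of $\Y$ with group $W_1\times W_3$. Here $W_1\cong W$ changes $\B_1$ and $\B_2$ simultaneously, and $W_3\cong W$ changes $\B_3$.

The variety of quadruples $(C_1,\B_1,C_2,\B_2)$ with $t_1t_2=1$ is irreducible, and its generic point has opposite Borel subgroups. By Part 3) of Lemma~\ref{l:pants}, $\tilde\Y\cap\mathcal P^\circ$ is dense in $\tilde\Y$. Therefore
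\[
L_\h:=\C(\tilde\Y)^{\bG\times Z}=\C(\bT\times T\times\T),
\]
where the first two coordinates are $t_1$ modulo $Z$ and $t_3$. The group $W_1\times W_3$ acts faithfully on these two coordinates. Hence $L_\h$ is a Galois extension of
\[
K_\h:=\C(\Y)^{\bG\times Z}
\]
with group $W_1\times W_3$, and $\bG$ acts generically freely on $\Y/Z$. Let $E_\h$ be the resulting torsor over $K_\h$. Set
\[
\Omega_\h:=\omega_{\mathsf P}|_{t_2=t_1^{-1}}\,dt_1\,dt_3.
\]
This is the invariant form of the torus $\bT\times T\times\T$.

\begin{lemma}\label{l:fix}
The following statements hold:
\begin{enumerate}[1)]
\item Every element of $W_1\times W_3$ preserves $\Omega_\h$ up to a sign;
\item The simple reflection $s_i\in W_1$ fixes the generic point of the divisor $\{t_1^{\alpha_i}=1\}$ in $\bT\times T\times\T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1) follows from the invariance of $\omega_{\mathsf P}$. By Part 3) of Lemma~\ref{l:pants}, the unipotent factors $u_\pm$ of $C_1$ and $C_2$ are generic at a generic point of the divisor. Thus $C_1$ and $C_2$ are regular there, and the action of $s_i$ is defined at this point. If $t_1^{\alpha_i}=1$, then $s_i$ fixes $t_1$ and $t_2$. Hence it fixes $\B_1$ and $\B_2$, and it does not move $\B_3$.
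\end{proof}

For each $i\in[1,g]$, consider the rational map $R\dashrightarrow\Y$ given by $(C_1,C_2)=(A_i,B_iA_i^{-1}B_i^{-1})$. It is dominant, because the commutator map is dominant and $g\geq2$. It is equivariant for $\bG$ and descends to $R/Z^{2g}\dashrightarrow\Y/Z$. Consequently, $\bG$ acts generically freely on $R/Z^{2g}$. We obtain subfields $K_1,\ldots,K_g\subset\bar K$, each a copy of $K_\h$, and for each $i$,
\begin{equation}\label{eq:pull}
E\cong E_\h\otimes_{K_i}\bar K.
\end{equation}

\subsection{Gluing}
\begin{proposition}\label{p:glue}
Let $g\geq3$. There is a finite extension $\tilde K$ of $\C(X)$ that contains a copy $L_i\supset K_i$ of $L_\h$ for each $i\in[1,g]$, and in which
\begin{equation}\label{eq:glue}
\Omega_X\doteq\Omega_1\cdots\Omega_g\,d\log f_1\cdots d\log f_m.
\end{equation}
Here $\Omega_i$ is the copy of $\Omega_\h$ in $L_i$, and $f_1,\ldots,f_m\in\tilde K$.
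\end{proposition}
\begin{proof}
We first recall how the forms~\eqref{eq:omega} glue. Put $\omega_\Sigma:=\Omega_{X_{G,\zeta}}$.

\emph{A separating curve.} Suppose that a curve with monodromy $C$ cuts $\mathsf S$ into $\mathsf S_1$ and $\mathsf S_2$. The representation space of $\mathsf S$ is a fiber product over $G$. Its volume form is $\eta_1\eta_2\,dC$, where $\eta_j:=\Haar_{\mathsf S_j}/dC$. For $\mathsf S=\Sigma$ this is~\eqref{eq:witten}, with the two monodromies identified after a shift by $\zeta$. Conjugate $C$ to $t\in T$. By~\eqref{eq:weyl}, the quotient forms for $\mathsf S_j$ and for $\mathsf S$ are
\[
\Delta(t)^2\,\eta_j\,dt/d\bar t\qquad\text{and}\qquad\Delta(t)^2\,\eta_1\eta_2\,dt/d\bar t.
\]
In the second form, only the diagonal of $\bT\times\bT$ is factored out. This leaves a $\bT$-torsor of gluings, with invariant form $d\tau$. Thus $\omega_{\mathsf S}\doteq\omega_{\mathsf S_1}\omega_{\mathsf S_2}\,dt\,d\tau$.

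\emph{A one-holed torus.} Write $A=\gamma_1t\gamma_1^{-1}$ and $BA^{-1}B^{-1}=\gamma_2t^{-1}\gamma_2^{-1}$. Then $B=\gamma_2\tau\gamma_1^{-1}$ with $\tau\in T$, and
\[
dA\,dB\doteq\Delta(t)^2\,dt\,d(\gamma_1T)\,d(\gamma_2T)\,d\tau.
\]
Comparing this with~\eqref{eq:weyl} for $C_1$ and $C_2$, we obtain $\omega_{\mathsf S}\doteq\omega_{\mathsf P}|_{t_1=t,\,t_2=t^{-1}}\,dt\,d\tau$.

Now cut $\Sigma$ into $g$ one-holed tori and a sphere with $g$ holes. Since $g\geq3$, the $g$ cutting curves are distinct. Cut all the pieces further into pairs of pants. Gluing the charts of Lemma~\ref{l:pants} gives an irreducible variety of dimension $(2g-2)\dim G$ with a generically finite map to $X_{G,\zeta}$. This map is dominant, because $R$ is irreducible. On this variety,
\[
\Omega_{X_{G,\zeta}}\doteq\prod_{\mathsf P}\omega_{\mathsf P}\prod_c dt_c\,d\tau_c,
\]
where $c$ runs over the $3g-3$ curves. The $i$th handle accounts for one pair of pants and two curves, and these are different for different $i$. The corresponding factors $\omega_{\mathsf P}$ and $dt_c$ multiply to $\Omega_i$. Each remaining factor is the invariant form of a torus or of a torsor under a torus, so over a finite extension it is a product of logarithmic differentials.

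Finally, $\Omega_X$ pulls back to the product of the volume forms of the factors in~\eqref{eq:X}. By the above, each factor other than the first contributes a product of logarithmic differentials over a finite extension.
\end{proof}

\section{Ramification of the universal torsor}\label{s:ram}
The objective of this section is Proposition~\ref{p:est}. We first show that $E_\h$ is unramified at monomial valuations, and then we add up the contributions of the handles.

\subsection{Reflections of a torus}
The last step in the following proof is a piecewise linear case of M.~H.~A.~Newman's theorem on periodic transformations.

\begin{lemma}\label{l:refl}
Let $z,x_2,\ldots,x_d$ be coordinates on a torus $\T'$, and let $s$ be a birational involution of $\T'$. Suppose that $s^*\Omega_{\T'}=\pm\Omega_{\T'}$, that $s^*z=z^{-1}$, and that $s$ fixes the generic point of $\{z=1\}$. Then $s$ fixes every monomial valuation $v$ with $v(z)=0$.
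\end{lemma}
\begin{proof}
Put $x_1:=(z-1)/(z+1)$, so that $s^*x_1=-x_1$. The form
\[
\Omega':=d\log x_1\cdots d\log x_d=\frac{2z}{z^2-1}\,\Omega_{\T'}
\]
is preserved by $s$ up to a sign. For $\lambda\in\mathbb R^d$, let $v_\lambda$ refer to the coordinates $x_1,\ldots,x_d$, and set
\[
\sigma(\lambda):=\big(v_\lambda(s^*x_1),\ldots,v_\lambda(s^*x_d)\big).
\]
The map $\sigma$ is continuous, and it is linear on the cones of some complete fan. By Part 3) of Lemma~\ref{l:ld} applied to $\Omega'$, the involution $s$ permutes the $v_\lambda$ with rational $\lambda$. Hence $v_\lambda\circ s^*=v_{\sigma(\lambda)}$ for such $\lambda$, and $\sigma$ is an involution of $\mathbb R^d$.

For $\lambda_0:=(1,0,\ldots,0)$, the valuation $v_{\lambda_0}$ is the order of vanishing along $\{z=1\}$. By assumption, $v_{\lambda_0}(s^*x_j/x_j-1)>0$ for $j\geq2$. These inequalities persist near $\lambda_0$. Thus $\sigma$ is the identity near $\lambda_0$, and therefore on some maximal cone.

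Suppose that $\sigma$ is the identity on a maximal cone. Let $\ell$ be the linear map by which $\sigma$ acts on a maximal cone adjacent to it along a wall. Then $\ell$ fixes the hyperplane of the wall pointwise. It preserves the sides of this hyperplane, because $\sigma$ is injective. Near an interior point of the wall, $\sigma$ thus maps the second cone into itself, so $\ell^2=1$. A linear involution that fixes a hyperplane and preserves its sides is the identity. Passing from cone to cone, we conclude that $\sigma$ is the identity everywhere.

It remains to note that the monomial valuations of $\T'$ with $v(z)=0$ are exactly the $v_\lambda$ with $\lambda$ rational and $\lambda_1=0$, since $\C(z)=\C(x_1)$.
\end{proof}

\subsection{The case of one handle}
\begin{proposition}\label{p:handle}
Let $v$ be a nontrivial monomial valuation of $L_\h=\C(\bT\times T\times\T)$. Then $E_\h$ is unramified at the restriction of $v$ to $K_\h$.
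\end{proposition}
\begin{proof}
Normalize $v$ so that its value group is $\Z$. Let $\lambda_1$ and $\lambda_3$ be the coweights given by the valuations of $t_1$ and $t_3$. By Lemma~\ref{l:ld} and Part 1) of Lemma~\ref{l:fix}, the conjugates of $v$ under $W_1\times W_3$ are monomial. We may thus assume that $\lambda_1$ is dominant.

\emph{Step 1: the decomposition group.} Let $\mathcal D\subseteq W_1\times W_3$ be the stabilizer of $v$. Its projection to $W_1$ lies in the stabilizer $\mathcal D_1$ of $\lambda_1$. The group $\mathcal D_1$ is generated by the simple reflections $s_i$ with $v(t_1^{\alpha_i})=0$. A simple root is a primitive character of $\bT$, so by Lemmas~\ref{l:fix} and~\ref{l:refl}, each such $s_i$ fixes $v$. It follows that
\[
\mathcal D=\mathcal D_1\times\mathcal D_3,\qquad\mathcal D_3\subseteq W_3.
\]

Suppose that $w\in\mathcal D$ acts trivially on the residue field. Distinct characters of $\bT\times T$ with valuation zero have distinct residues, so $w$ fixes the annihilator of $(\lambda_1,\lambda_3)$ pointwise. Since $w$ also fixes $(\lambda_1,\lambda_3)$, we get $w=1$. Hence the extension of completions $\hat L/\hat K$ is unramified, with Galois group $\mathcal D$. Choose a uniformizer $\varpi\in\hat K$.

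\emph{Step 2: the cocycle.} The Borel subgroup $\B_1$ reduces $E_\h$ over $L_\h$ to a Borel subgroup of $\bG$, so $E_\h$ is trivial over $L_\h$. Choose a trivialization in which the image of $C_1$ in $\bG$ equals $t_1\in\bT(L_\h)$. The centralizer of this generic element is $\bT$. Therefore the cocycle $w\mapsto n_w$ that defines $E_\h$ has the form
\[
n_w=\tau_w\,\dot w_1,\qquad\tau_w\in\bT(L_\h),
\]
where $w_1$ is the $W_1$-component of $w$ and $\dot w_1\in\bG(\C)$ is a representative of $w_1$. For $w\in\mathcal D$, set $c_w:=v(\tau_w)\in P^\vee$. Then
\[
c_{ww'}=c_w+w_1(c_{w'}),\qquad w,w'\in\mathcal D.
\]

\emph{Step 3: the cocycle $c$ is a coboundary.} On $\mathcal D_3$, the map $c$ is a homomorphism from a finite group to a lattice, so it vanishes. For $s_i\in\mathcal D_1$, we have $c_{s_i}+s_i(c_{s_i})=0$, so $c_{s_i}\in\mathbb Q\alpha_i^\vee$. We claim that $c_{s_i}\in Q^\vee$.

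Consider the Kottwitz homomorphism
\[
\kappa:\bG(\hat L)\longrightarrow H^1(\hat L,Z)=(P^\vee/Q^\vee)\otimes\hat L^*\xrightarrow{\ v\ }P^\vee/Q^\vee.
\]
It is invariant under $\mathcal D$ and trivial on $\bG(\C)$, and $\kappa(n_{s_i})=c_{s_i}$ modulo $Q^\vee$. The group $W_1$ does not move $\B_3$. Hence $E_\h$ reduces to a Borel subgroup over the fixed field of $W_1$, and it is trivial over that field. Thus $n_{s_i}=\gamma^{-1}s_i(\gamma)$ for some $\gamma\in\bG(L_\h)$, and $\kappa(n_{s_i})=0$. This proves the claim.

We conclude that $c_{s_i}=k_i\alpha_i^\vee$ with $k_i\in\Z$. Since the $\alpha_i$ are simple roots, there is a coweight $y\in P^\vee$ with $\langle\alpha_i,y\rangle=k_i$ for all $s_i\in\mathcal D_1$. The cocycles $c_w$ and $y-w_1(y)$ agree on generators of $\mathcal D$, so they coincide.

The equivalent cocycle $y(\varpi)^{-1}\,n_w\,y(\varpi)$, $w\in\mathcal D$, takes values in the points of $\bG$ over the valuation ring of $\hat L$. Since $\hat L/\hat K$ is unramified, it defines a torsor over the valuation ring of $\hat K$ that extends $E_\h$.
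\end{proof}

\subsection{Proof of Proposition~\ref{p:est}}
Extend $\ord_D$ to a valuation $v$ of the field $\tilde K$ from Proposition~\ref{p:glue}, and set $e_i:=\ld_{\Omega_i}(v|_{L_i})$. By Lemma~\ref{l:ld} and formula~\eqref{eq:glue},
\[
1+\ord_D\Omega_X\geq e_1+\cdots+e_g,\qquad e_i\geq0.
\]

Suppose that $e_i=0$ for some $i$. Then $v|_{L_i}$ is monomial. If it is trivial, then $K_i$ lies in the valuation ring of $D$. If it is nontrivial, then $E_\h$ is unramified at $v|_{K_i}$ by Proposition~\ref{p:handle}. In both cases, \eqref{eq:pull} shows that $E$ is unramified at $D$, contrary to the assumption. Thus $e_i>0$ for every $i$.

Let $\eta$ be the form $\eta_{v|_{K_i}}$ of the field $K_i$, and write $\Omega_i=f\eta$ with $f\in L_i$. By Lemma~\ref{l:fix}, the Galois group of $L_i/K_i$ multiplies $f$ by signs, so $f^2\in K_i$. Since $v$ takes integer values on $K_i\subset\C(X)$, we have $e_i=v(f)\in\frac12\Z$. Hence $e_i\geq\frac12$ for every $i$, and the proposition follows.\qed

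\section{Non-vanishing of the invariants}\label{s:nonvan}
In this section, we prove Proposition~\ref{p:nonvan}. Recall that twisting $G$ by a $\bG$-torsor over a field $F\supseteq\C$ gives a connected semisimple $F$-group, and that the $F$-points of such a group are Zariski dense.

\subsection{The case of trivial center}
Here $\zeta=1$. By (I4), there are an invariant $\inv$ and a torsor $E'$ over some field $F$ with $\inv(E')\neq0$. Choose $F$-points $x,y$ of the twisted group whose common centralizer is finite. Since $[x,y][y,x]=1$, the tuple $(x,y,y,x,1,\ldots,1)$ is a smooth $F$-point of ${}^{E'}\!R$. By Lemma~\ref{l:spec}, $\inv(E)\neq0$.

\subsection{The case of nontrivial center}
We prove that $\inv_\chi(E)\neq0$ for every nontrivial character $\chi$ of $Z$. For $\SL_n$, this says that the Brauer class has order $n$.

It suffices to treat $g=2$. Indeed, appending identity elements to the generic tuple of genus two gives a smooth point on the twist of $R$ by the universal torsor of genus two, and Lemma~\ref{l:spec} applies.

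\paragraph{Separating the two handles.} For $p=(A,B)\in G^2$, write $\mu(p):=[A,B]$. Let $O\subset T/W$ be the dense open set of regular semisimple classes $c$ such that neither $c$ nor $\zeta c^{-1}$ meets the derived group of a proper Levi subgroup. Set
\[
M:=\{(p_1,p_2)\mid\ch\mu(p_1)=\ch(\zeta\mu(p_2)^{-1})\in O\}.
\]
For a point of $M$, each $p_j$ has a finite centralizer. Otherwise it would be centralized by a nontrivial subtorus of the centralizer of $\mu(p_j)$, and it would lie in a proper Levi subgroup. Hence $M\to O$ is smooth.

The generic fiber of $\ch\circ\mu$ is geometrically irreducible. Indeed, once Borel subgroups containing $A$ and $[A,B]$ are chosen, $G^2$ becomes generically a $T$-torsor over $\tilde\Y$, and the generic fiber of $t_3$ on $\tilde\Y$ is geometrically irreducible by Section~\ref{s:handle}. Thus $M$ is irreducible, and $\C(T/W)$ is algebraically closed in
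\[
F:=\C(M)^{\bG\times\bG}.
\]

The action of $\bG\times\bG$ on $M$ defines two $\bG$-torsors $E_1,E_2$ over $F$. Let $V$ be the $F$-variety of isomorphisms $E_2\to E_1$ that carry $\zeta\mu(p_2)^{-1}$ to $\mu(p_1)$. Then $\C(X_{G,\zeta})=F(V)$, and $E$ is the extension of $E_1$ to this field. The variety $V$ is a torsor under the maximal torus $\bT'$ that centralizes $\mu(p_1)$ in the twist of $\bG$ by $E_1$. The character lattice of $\bT'$ is $Q$, and the Galois group of $F$ acts on it through the whole of $W$. The image of $[V]$ under $H^1(F,\bT')\to H^2(F,Z)$ is, up to a sign, the difference of the Tits classes of $E_1$ and $E_2$.

\paragraph{The classes killed by $V$.} For a torsor under a torus, the kernel of $\Br F\to\Br F(V)$ consists of the cup products of $[V]$ with the first cohomology classes of the character lattice \cite[\S6]{Sa}. Here this cohomology group is $H^1(F,Q)=H^1(W,Q)$.

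A cocycle $c:W\to Q$ satisfies $c_{s_i}\in\mathbb Q\alpha_i\cap Q=\Z\alpha_i$. As in Step 3 of the proof of Proposition~\ref{p:handle}, it is therefore the coboundary of an element of $P$. Hence every class in $H^1(W,Q)$ comes from $P/Q$, which is the character group of $Z$. We conclude that the kernel consists of the classes $\inv_{\chi'}(E_1)-\inv_{\chi'}(E_2)$.

Suppose now that $\inv_\chi(E)=0$. Then for some character $\chi'$, in additive notation,
\begin{equation}\label{eq:rel}
\inv_{\chi-\chi'}(E_1)+\inv_{\chi'}(E_2)=0\quad\text{in }\Br F.
\end{equation}

\paragraph{Specialization.} Let $E'$ be any $\bG$-torsor over any field $F'\supseteq\C$. Twist $M$ by $E'$ in the first factor and by the trivial torsor in the second. We claim that the result has an $F'$-point.

Choose a pair $p_1$ of $F'$-points of the twisted group with $\ch\mu(p_1)\in O$. Using the section of $\ch$, choose $C\in G(F')$ with $\ch C=\ch\mu(p_1)$. By a theorem of Ellers and Gordeev~\cite{EG}, every noncentral element of a split simply connected simple group over an infinite field is a commutator of rational points. Thus $\zeta C^{-1}=\mu(p_2)$ for some $p_2\in G(F')^2$, and the claim holds.

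Since $M$ is smooth, Lemma~\ref{l:spec} and~\eqref{eq:rel} give $\inv_{\chi-\chi'}(E')=0$. Exchanging the roles of the two factors gives $\inv_{\chi'}(E')=0$. Hence $\inv_\chi(E')=0$ for all $E'$, and $\chi$ is trivial by (I4). This completes the proof of Proposition~\ref{p:nonvan}.\qed

\section{Proofs of the main results}\label{s:proofs}
In this section, we combine Propositions~\ref{p:est} and~\ref{p:nonvan}.

\subsection{Proof of Theorem~\ref{t:main}}
Let $\inv$ be the invariant from Proposition~\ref{p:nonvan}. By (I3), the class $\inv(E)$ remains nonzero over the function field of the product in~\eqref{eq:X}. Hence it is nonzero over the subfield $\C(X)$.

Suppose that $\C(X)=\C(x_1,\ldots,x_d)$ and $\Omega_X\doteq d\log x_1\cdots d\log x_d$. For every irreducible hypersurface $D\subset\mathbb A^d$, we have
\[
1+\ord_D\Omega_X\leq1<g/2.
\]
By Proposition~\ref{p:est}, $E$ is unramified at every such $D$. Then $\inv(E)=0$ by (I1) and (I2), which is a contradiction.

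In a log-canonical coordinate system, the symplectic form is a combination of the forms $d\log x_i\wedge d\log x_j$ with constant coefficients. Its top power is then a constant multiple of $d\log x_1\cdots d\log x_d$, and Part 1) follows. Any extended cluster of a structure listed in Part 2) is a log-canonical coordinate system, so Part 2) follows as well.\qed

\subsection{Proof of Theorem~\ref{t:irr}}\label{s:irr}
Write $n=p^k$ and $X:=X_{\SL_n,\zeta}$. Over $K:=\C(X)$, the universal torsor is a central simple algebra $\mathcal A$ of degree $n$, and the $A_i,B_i$ are elements of $\mathcal A$ of reduced norm one. By Proposition~\ref{p:nonvan}, the class $\beta:=p^{k-1}[\mathcal A]$ is nonzero. We show that its residue vanishes at every nontrivial valuation $v$ of $K$.

Since $\zeta$ is primitive, every tuple in $R$ is irreducible, as one sees by taking determinants on an invariant subspace. Thus $R\to X$ is a $\PGL_n$-torsor. If $v$ is nonnegative on $\C[X]$, then the torsor is unramified at $v$.

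Otherwise, recall that $\C[X]$ is generated by the traces of words in the $A_i,B_i$ \cite{Pro}. Some word therefore has a reduced trace of negative valuation. Its reduced characteristic polynomial is monic with constant term $\pm1$, so its Newton polygon has at least two slopes. Over the completion $\hat K$, this polynomial is a product of two nonconstant coprime factors. In a division algebra, a reduced characteristic polynomial is a power of an irreducible one. Hence $\mathcal A\otimes\hat K$ is not a division algebra. Its index divides $p^{k-1}$, and $\beta$ vanishes over $\hat K$.

Thus the unramified Brauer group of $K$ is nonzero, and $X$ is not stably rational~\cite{AM,CTO}.\qed

\subsection{Proof of Corollary~\ref{c:skein}}
Let $\mathcal S$ be the skein algebra of $\Sigma$ over $\C[q^{\pm1}]$, where $q$ is the Kauffman variable, and put $\hbar:=q+1$. The algebra $\mathcal S$ is a Noetherian domain and a free module. Moreover, $\mathcal S/\hbar\mathcal S=\C[X_{\SL_2,1}]$, and the commutator divided by $\hbar$ induces a nonzero multiple of the Goldman bracket~\cite{BFK,PS}. The $\hbar$-adic valuation $\nu$ extends to the skew field of fractions $\mathcal F$, with residue field $\C(X_{\SL_2,1})$.

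The center of $\mathcal F$ is $\C(q)$. Indeed, the residue of a central element is a Casimir, hence a constant. By induction, a central element $z$ is the $\nu$-adic sum of a Laurent series in $\hbar$ with complex coefficients. Write $az=b$ with $a,b\in\mathcal S$ and $a\neq0$. Comparing one coordinate in a basis of $\mathcal S$, we see that the series is a rational function.

Suppose that $\mathcal F$ is the skew field of a quantum torus with generators $x_i$ and matrix $(c_{ij})$. The matrix is nondegenerate, for otherwise a nonconstant monomial would be central. Rescale the generators so that $\nu(x_i)=0$. Since the residue field is commutative, the $c_{ij}$ are even. The residues $\bar x_i$ satisfy
\[
\{\bar x_i,\bar x_j\}=c\,c_{ij}\,\bar x_i\bar x_j
\]
with a fixed constant $c\neq0$. By nondegeneracy, they are algebraically independent. Therefore the valuation of a Laurent polynomial in the $x_i$ is the minimum of the valuations of its coefficients, and the $\bar x_i$ generate the residue field. They form a log-canonical coordinate system, contrary to Theorem~\ref{t:main}.\qed

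\end{document}
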